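\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{bbthm}{Bleichenbacher's Theorem}
\newtheorem*{rsthm}{The Riesz--Sobolev inequality on the circle}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Exactly when the sieve works, and how well}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Psi(x;\CP)$ count the integers up to $x$ composed of primes from a set $\CP$, and suppose that $\CP$ has relative density $\delta(t)$ among the primes of size about $x^t$. For every function $\delta$ we find the best possible asymptotic lower and upper bounds for the ratio of $\Psi(x;\CP)$ to its expected value. It follows that $\delta$ guarantees the expected order of magnitude if and only if there is a positive measure of partitions $1=t_1+\dots+t_k$ with every $\delta(t_i)$ positive and
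\[ \delta(t_1)+\dots+\delta(t_k)>1. \]
This turns the sufficient condition of Matom\"aki and Shao into an exact criterion. When $\CP\subseteq[2,x^\alpha]$ with $\alpha<1/2$, we also obtain the sharp bounds in every interval of length $x^{1/2+\alpha+\eps}$. This gives a partial answer to a question of Granville, Koukoulopoulos and Matom\"aki about sieving intervals far from the origin.
\end{abstract}

\maketitle

\section{Introduction}

Given a set $\CP$ of primes $\le x$, write $\CP^c$ for the remaining primes $\le x$, and $\Psi(x;\CP)$ for the number of $n\le x$ having all their prime factors in $\CP$. The sieve of Eratosthenes predicts that $\Psi(x;\CP)$ is of size $xV$, where
\[
V:=\prod_{p\in\CP^c}\Bigl(1-\frac1p\Bigr).
\]
Hall \cite{Hall} showed that $\Psi(x;\CP)\le(e^\gamma+o(1))xV$, but no matching lower bound holds in general. Following Erd\H{o}s and Ruzsa \cite{ER}, Hildebrand \cite{Hi} proved that smooth numbers are the worst case when only the size of $V$ is prescribed (see also \cite{GS}).

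Granville, Koukoulopoulos and Matom\"aki \cite{GKM} asked for which $\CP$ the sieve \emph{works}, meaning that $\Psi(x;\CP)\gg xV$. Their conjectured sufficient condition was established by Matom\"aki and Shao \cite{MS}: one has $\Psi(x;\CP)\gg_{\eps_0,v}xV$ whenever
\begin{equation}\label{eq:MS}
\sum_{\substack{p\in\CP\\ x^{1/v}<p\le x^{1/u}}}\frac1p\ge\frac{1+\eps_0}{u}
\end{equation}
for some $\eps_0>0$ and $v\ge u\ge1$. The constant $1$ here cannot be lowered. However, much weaker information about the distribution of $\CP$ can force the sieve to work, and the constant obtained in \cite{MS} comes from the arithmetic removal lemma. In this paper we find both the exact condition and the exact constant.

We consider families $\CP=\CP_x$ with $x\to\infty$, possibly along a sequence. A family has \emph{profile} $\delta\colon(0,1]\to[0,1]$ if
\[
\sum_{\substack{p\in\CP\\ x^a<p\le x^b}}\frac1p\longrightarrow\int_a^b\delta(t)\frac{dt}{t}\qquad\text{for all }0<a<b\le1.
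\]
By Mertens' theorem and weak compactness, every family has a measurable profile along a subsequence, so this is not a regularity assumption. Nothing is assumed about the primes of size $x^{o(1)}$, or about how $\CP$ is distributed in ranges $[y,y^{1+o(1)}]$. We extend $\delta$ by zero to $\R$, and put
\[
\lambda_\eps=\int_\eps^1\delta(t)\frac{dt}t,\qquad \lambda=\lim_{\eps\to0}\lambda_\eps\in[0,\infty].
\]

Let $A(d)$ be the arc of length $d$ centered at $0$ in $\T=\R/\Z$. Put $\varphi_+=0$ and $\varphi_-=1/2$. For $k\ge2$ and $d_i\in[0,1]$ define
\begin{equation}\label{eq:K}
K^\pm(d_1,\dots,d_k):=1_{A(d_1)}*\dots*1_{A(d_k)}(\varphi_\pm)
=\sum_{m\in\Z}(\pm1)^m\prod_{i=1}^k\frac{\sin\pi md_i}{\pi m},
\end{equation}
where the term $m=0$ is $d_1\dotsm d_k$. Finally let
\[
F^\pm_\eps(y):=\sum_{k\ge2}\frac1{k!}\int_{\substack{t_1+\dots+t_k=y\\ t_1,\dots,t_k>\eps}}
K^\pm\bigl(\delta(t_1),\dots,\delta(t_k)\bigr)\frac{dt_1\dotsm dt_{k-1}}{t_1\dotsm t_k}
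\]
and
\begin{equation}\label{eq:R}
R^\pm(\delta):=\lim_{\eps\to0}e^{\gamma-\lambda_\eps}F_\eps^\pm(1).
\end{equation}

\begin{theorem}\label{th:main}
The limits \eqref{eq:R} exist for every measurable $\delta\colon(0,1]\to[0,1]$, and every family with profile $\delta$ satisfies
\[
R^-(\delta)-o(1)\le\frac{\Psi(x;\CP)}{xV}\le R^+(\delta)+e^{\gamma-\lambda}+o(1).
\]
Each of the two bounds is attained by some family with profile $\delta$. They coincide if $\int_0^1\delta(t)^3\,dt/t=\infty$.
\end{theorem}

The term $e^{\gamma-\lambda}$ counts the primes close to $x$, which the profile does not see. The theorem leads to the following criterion.

\begin{theorem}\label{th:crit}
The following are equivalent.
\begin{itemize}
\item[(i)] Every family with profile $\delta$ satisfies $\Psi(x;\CP)\gg xV$.
\item[(ii)] $R^-(\delta)>0$.
\item[(iii)] For some $k\ge2$, the solutions of $t_1+\dots+t_k=1$ with
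\[
\delta(t_1)\dotsm\delta(t_k)>0\qquad\text{and}\qquad\delta(t_1)+\dots+\delta(t_k)>1
\]
form a set of positive $(k-1)$-dimensional measure.
\end{itemize}
\end{theorem}

For example, let $\delta$ equal $d$ on $(1/4,1/2]$ and $0$ elsewhere. Then \eqref{eq:MS} needs $d>1/\log4=0.72\ldots$, while the true threshold is $d>1/3$. For $d=1/2$ we have $K^-(d,d,d)=1/16$ and $K^+(d,d,d)=3/16$, against the value $d^3=1/8$ for a random set. More generally, density greater than $1/k$ in any neighborhood of $t=1/k$ is enough, however small the sum of the reciprocals may be.

The extremal sets are essentially the Bohr sets
\begin{equation}\label{eq:bohr}
\bigl\{p=x^t\colon\|(N+\varphi_\pm)t\|<\delta(t)/2\bigr\}
\end{equation}
with $N$ a large integer. For $\delta(t)=t$ and the lower sign, these are the examples used in \cite{GKM} to show that \eqref{eq:MS} is sharp. For that profile $\sum\delta(t_i)=1$ for every partition, so it lies exactly on the boundary of (iii).

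The same constants govern short intervals, almost down to length $\sqrt x$ when $\CP$ has no large primes.

\begin{theorem}\label{th:short}
Fix $\alpha>0$ and $\theta$ with $1/2+\alpha<\theta<1$. If $\CP\subseteq[2,x^\alpha]$ has profile $\delta$, then uniformly for $x^\theta\le h\le x$,
\[
R^-(\delta)-o(1)\le\frac{\Psi(x;\CP)-\Psi(x-h;\CP)}{hV}\le R^+(\delta)+o(1).
\]
Each bound is attained by some such family.
\end{theorem}

The introduction of \cite{GKM} closes by asking whether a condition such as \eqref{eq:MS} also controls the sieving of an arbitrary interval of length $x$. We can show that it does for intervals as far out as $x^{2-2/u-\eps_0}$.

\begin{corollary}\label{cor:int}
Fix $\eps_0>0$ and $v\ge u>2$. If $x$ is large, $\CP$ satisfies \eqref{eq:MS} and $0\le T\le x^{2-2/u-\eps_0}$, then $(T,T+x]$ contains $\gg_{\eps_0,u,v}xV$ integers with no prime factor in $\CP^c$.
\end{corollary}

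Previously, intervals of length $x^{1-1/(3ev)}$ at height $x$ were reached in \cite[Remark 1.4]{GKM}, with a large constant in place of $\eps_0$. Matom\"aki and Radziwi{\l}{\l} found smooth numbers in all intervals of length $C\sqrt x$ in \cite{MR}. In \cite{MR2} they treated almost all very short intervals, for sets $\CP$ having positive relative density at every scale up to a power of $x$.

Our results have three limitations. The question about intervals remains open for larger $T$. Our error terms are qualitative, so we do not recover the dependence on a growing $v$ found in \cite{MS}. Also, Theorem~\ref{th:crit} classifies profiles: when (iii) fails, the sieve fails for some sets with that profile, but it may work for others.

The main ingredient, which takes the place of the removal lemma, is the following inequality. For sets it is due to Baernstein \cite{Ba}; for the form stated see \cite[Theorem 1.5]{CI}.

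\begin{rsthm}
If $f,g,h\colon\T\to[0,1]$ are measurable with integrals $a,b,c$, then
\[
\int_\T(f*g)\,h\le\int_\T(1_{A(a)}*1_{A(b)})\,1_{A(c)}.
\]
\end{rsthm}

We replace the primes by a bounded, nearly periodic function, and apply this inequality separately to each partition of $1$. The result is sharp because the one set \eqref{eq:bohr} is extremal for all partitions at once. Kneser-type theorems have been applied to products of primes by Ramar\'e and Walker \cite{RW} and by Matom\"aki and Ter\"av\"ainen \cite{MT}; see also \cite{MMT}. Our passage to a bounded function adapts Green's Bohr set smoothing \cite{Gr}, and is an Archimedean counterpart of the multiplicative dense model theorem of \cite{MT}. The bound for large values that we use is a simple case of the Hal\'asz--Montgomery inequality for primes from \cite{MR}.

\section{Some initial reductions}\label{sec:red}

Throughout, $L=\log x$ and $t_p=\log p/L$. We write $e(s)=e^{2\pi is}$ and $\widehat\nu(\xi)=\int e(-\xi s)\,d\nu(s)$. Integrals over $t_1+\dots+t_k=y$ are with respect to $dt_1\dotsm dt_{k-1}$. In this section we deduce all our results from a statement about products of a fixed number of primes.

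\begin{proposition}\label{prop:k}
Let $\CP$ have profile $\delta$. Fix intervals $I_i=(a_i,b_i]$ with $0<a_i<b_i\le1$, for $1\le i\le k$. Let $\nu_i$ be the measure with mass $t_p/p$ at $t_p$ for each $p\in\CP$ with $t_p\in I_i$. Put $\delta_i=\delta1_{I_i}$ and
\[
\CK^\pm(y)=\int_{t_1+\dots+t_k=y}K^\pm\bigl(\delta_1(t_1),\dots,\delta_k(t_k)\bigr).
\]
Let $y=y(x)\to y_0$, and suppose that $\Delta=\Delta(x)$ satisfies one of the following.
\begin{itemize}
\item[(A)] We have $x^{-\tau}\le\Delta\le L^{-2}$ for a fixed $\tau\in(0,1)$, and there are disjoint sets $S_1,S_2$ with $S_1\cup S_2\subsetneq\{1,\dots,k\}$ and $\sum_{i\in S_j}a_i>\tau$ for $j=1,2$.
\item[(B)] We have $k=2$ and $\Delta=L^{-2}$.
\end{itemize}
Then
\[
\CK^-(y_0)-o(1)\le\frac{(\nu_1*\dots*\nu_k)\bigl((y-\Delta,y]\bigr)}{\Delta}\le\CK^+(y_0)+o(1).
\]
\end{proposition}

\subsection{Properties of the constants}
The functions $K^\pm$ are symmetric and vanish if some $d_i=0$. Both equal $d_1\dotsm d_k$ if every $d_i\in\{0,1\}$. It is also clear from the definition that
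\begin{equation}\label{eq:Kbasic}
0\le K^\pm(\mathbf d)\le d_2\dotsm d_k,\qquad
|K^\pm(\mathbf d)-K^\pm(\mathbf d')|\le\sum_i|d_i-d_i'|.
\end{equation}
Since translation is continuous in $L^1$, the second inequality shows that $\CK^\pm$ and $F_\eps^\pm$ are continuous. The convolution in \eqref{eq:K} is the periodization of the corresponding convolution on $\R$, so
\begin{equation}\label{eq:Kpos}
K^-(\mathbf d)>0\iff d_1\dotsm d_k>0\ \text{ and }\ d_1+\dots+d_k>1.
\end{equation}
This convolution is smallest at $1/2$ (a special case of Lemma~\ref{le:circle} below), and hence
\begin{equation}\label{eq:Kmono}
K^-(d_1,\dots,d_k,d)\ge d\,K^-(d_1,\dots,d_k).
\end{equation}

Write $\Phi_\eps^\pm=e^{\gamma-\lambda_\eps}F_\eps^\pm$. To study these functions we use a Poisson process $\Pi$ on $(\eps,1]$ with intensity $\delta(t)\,dt/t$, so that
\[
\E f(\Pi)=e^{-\lambda_\eps}\sum_{j\ge0}\frac1{j!}\int_{(\eps,1]^j}f(\{t_1,\dots,t_j\})\prod_{i=1}^j\delta(t_i)\frac{dt_i}{t_i}.
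\]
The sum $\Sigma_r$ of the points of $\Pi$ not exceeding $r$ satisfies
\begin{equation}\label{eq:moments}
\E\Sigma_r\le r,\qquad\E\Sigma_r^2\le2r^2.
\end{equation}

\begin{lemma}\label{le:equi}
The functions $\Phi^\pm_\eps$ are bounded on $[1/2,1]$, and $\Phi_\eps^\pm(y)-\Phi_\eps^\pm(1)\to0$ as $y\to1^-$, both uniformly in $\eps$. If $\int_0^1\delta(t)^3\,dt/t=\infty$, then $\Phi_\eps^+(1)-\Phi_\eps^-(1)\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ and $M$ be the sum and the maximum of $\Pi$, both zero if $\Pi$ is empty. Order the variables in $e^{-\lambda_\eps}F^\pm_\eps(y)$ so that $t_1>\dots>t_k$, and fix a small $\eta>0$.

By \eqref{eq:Kbasic}, the part with $t_2\le\eta$ is at most
\[
\E\Bigl[\frac{1}{y-\Sigma}\,1_{0<M\le\eta}\,1_{y-\Sigma>M}\Bigr].
\]
The event $\Sigma\le1/4$ contributes at most $4\,\mathbb P(0<M\le\eta)\le4(e^{-\lambda_\eta}-e^{-\lambda})$. The event that $\Sigma>1/4$ and $r/2<M\le r$ has probability $O(r^2)$ by \eqref{eq:moments}, and on it the integrand is at most $2/r$. Summing over $r=2^{-j}\eta$, we find that this part is $O(\eta+e^{-\lambda_\eta}-e^{-\lambda})$. This tends to $0$ with $\eta$, uniformly in $\eps$ and $y$.

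The part with $t_2>\eta$ equals
\[
\E\int_{\max(\eta,M)<t<(y-\Sigma)/2}\frac{H^\pm\bigl(\delta(y-\Sigma-t),\delta(t)\bigr)}{t\,(y-\Sigma-t)}\,dt.
\]
Here $H^\pm(a,b)=1_{A(a)}*1_{A(b)}*\varpi(\varphi_\pm)$, where $\varpi$ is the convolution of the uniform probability measures on $A(\delta(s))$ for $s\in\Pi$. We have $0\le H^\pm\le1$ and $|H^\pm(a,b)-H^\pm(a',b)|\le|a-a'|$. So this part is at most $\eta^{-2}$, and replacing $y$ by $1$ changes it by
\[
O\bigl(\eta^{-3}(1-y)+\eta^{-2}\|\delta(\cdot+1-y)-\delta\|_1\bigr).
\]
This proves the first two claims.

For the last claim, note that $|\sin\pi md|\le\pi|m|d(1-cd^2)$ for $m\ne0$ and $0\le d\le1$, with an absolute $c>0$. Expanding in Fourier series gives $|H^+-H^-|\ll\prod_{s\in\Pi}(1-c\delta(s)^2)$. The expectation of this product is $\exp(-c\int_\eps^1\delta(s)^3\,ds/s)$, which tends to $0$.
\end{proof}

\subsection{Deduction of the bounds in Theorems~\ref{th:main} and \ref{th:short}}\label{ss:bounds}
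We treat the two theorems together. In the \emph{long case} (Theorem~\ref{th:main}) put $h=x$, $\Delta=L^{-2}$ and $\iota=1$. In the \emph{short case} (Theorem~\ref{th:short}) fix $\tau$ with $1-\theta<\tau<1/2-\alpha$, and put $\Delta=x^{-\tau}$ and $\iota=0$. Fix $\eps<1/16$. In the short case we also require that
\begin{equation}\label{eq:room}
2\tau+2\alpha<1-2\sqrt\eps.
\end{equation}

We first count integers without small prime factors. For $X=x^y$, let $N(X)$ be the number of $b\in(Xx^{-\Delta},X]$ composed of primes from $\CP\cap(x^\eps,x]$. We claim that
\begin{equation}\label{eq:rough}
F_\eps^-(y)-o(1)\le\frac{N(X)}{X\Delta}\le F_\eps^+(y)+\frac\iota y+o(1)
\end{equation}
uniformly for $1-2\sqrt\eps\le y\le1$. By compactness and continuity we may assume that $y\to y_0$.

Prime values of $b$ do not occur in the short case. In the long case there are at most $(1+o(1))X\Delta/y$ of them, by the prime number theorem with its classical error term. The $b$ that are not squarefree number $O(X\Delta Lx^{-\eps}+x^{1/2})$ in the long case and $O(X\Delta Lx^{-\eps}+x^\alpha)$ in the short case. Both are $o(X\Delta)$. It remains to count ordered $k$-tuples of primes with weight $1/k!$, for $2\le k\le1/\eps$.

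Split $(\eps,1]$, or $(\eps,\alpha]$ in the short case, into finitely many intervals whose endpoints have ratio at most $1+\eta$. For a choice $I_1,\dots,I_k$ of these intervals, the number of tuples with $t_{p_i}\in I_i$ is
\[
(1+O_\eps(\eta))\frac{X}{a_1\dotsm a_k}(\nu_1*\dots*\nu_k)\bigl((y-\Delta,y]\bigr).
\]
If $\sum b_i<y_0$, then this vanishes for large $x$, and so does $\CK^\pm(y_0)$. Otherwise Proposition~\ref{prop:k} applies, as we now check. In the long case we use (B) for $k=2$, and (A) with $\tau=\eps/2$, $S_1=\{1\}$, $S_2=\{2\}$ for $k\ge3$. In the short case, \eqref{eq:room} gives $\sum a_i\ge y_0/(1+\eta)>2\tau+2\alpha$ for small $\eta$. Since each $a_i\le\alpha$, we can greedily select disjoint sets $S_1,S_2$, each with sum in $(\tau,\tau+\alpha]$, and some index is left over. Summing over all choices and letting $\eta\to0$ proves \eqref{eq:rough}.

Now let $x/L^2\le z\le x$. Consider the integers $n\in(zx^{-\Delta},z]$ composed of primes from $\CP$. This interval has length $\ell\sim z\Delta L$, and $\ell\ge x^{1/2}$. Write $n=ab$, where $a=a(n)$ collects the prime factors $\le x^\eps$.

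The upper bound sieve (see e.g.\ \cite{FI}) shows that an interval of length $Y\ge x^{1/4}$ contains $O(YV)$ integers free of primes from $\CP^c$. We use this to count the $n$ divisible by $p^j\le x^{1/4}$, and we use the trivial bound for larger prime powers. This gives
\[
\sum_n\log a(n)\ll\ell V\sum_{p\le x^\eps}\frac{\log p}{p-1}+x^\eps L^2(\ell x^{-1/4}+1)\ll\eps L\,\ell V.
\]
Hence only $O(\sqrt\eps\,\ell V)$ of our integers have $a>x^{\sqrt\eps}$. The others number $\sum_{a\le x^{\sqrt\eps}}N(z/a)$, where $a$ runs over integers composed of primes from $\CP\cap[2,x^\eps]$. Over all such $a$ we have
\[
\sum_a\frac1a=Z:=\prod_{\substack{p\in\CP\\ p\le x^\eps}}\Bigl(1-\frac1p\Bigr)^{-1},\qquad\sum_a\frac{\log a}a\ll\eps LZ.
\]
So the sum of $1/a$ over $a\le x^{\sqrt\eps}$ is $(1+O(\sqrt\eps))Z$. By Mertens' theorem, $Z\sim e^{\gamma-\lambda_\eps}LV$. Combining this with \eqref{eq:rough} and Lemma~\ref{le:equi}, we see that the number of $n$, divided by $\ell V$, lies between
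\[
\Phi_\eps^-(1)-r(\eps)-o(1)\qquad\text{and}\qquad\Phi_\eps^+(1)+\iota e^{\gamma-\lambda_\eps}+r(\eps)+o(1),
\]
where $r(\eps)\to0$ as $\eps\to0$.

The intervals $(zx^{-\Delta},z]$ have length $o(h)$, so we may approximate $(x-h,x]$ from inside and outside by unions of them. The integers below $x/L^2$ arise only when $h>x/2$, and they are negligible because $V\gg1/L$. Letting $\eps\to0$, we obtain
\begin{equation}\label{eq:sandwich}
\begin{split}
\limsup_{\eps\to0}\Phi_\eps^-(1)-o(1)&\le\frac{\Psi(x;\CP)-\Psi(x-h;\CP)}{hV}\\
&\le\liminf_{\eps\to0}\Phi_\eps^+(1)+\iota e^{\gamma-\lambda}+o(1).
\end{split}
\end{equation}

\subsection{The extremal sets}
Fix $\eps$ and a sign. Approximate $\delta$ in $L^1(\eps,1]$ by a step function $\delta'$ with values in $[0,1]$. In the short case we take $\delta'=0$ beyond $\alpha$. In the long case we take $\delta'=0$ near $t=1$ for the lower sign, and $\delta'=1$ near $t=1$ for the upper sign. By \eqref{eq:Kbasic}, the resulting changes in $\lambda_\eps$ and $F_\eps^\pm(1)$ are as small as we wish. For a positive integer $N$ let
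\[
T=\bigl\{t\in(\eps,1]\colon\|(N+\varphi_\pm)t\|<\delta'(t)/2\bigr\}.
\]
This is a finite union of intervals, and $1_T\to\delta'$ weakly as $N\to\infty$.

If $t_1+\dots+t_k=1$, then the points $(N+\varphi_\pm)t_i\in\T$ have sum $\varphi_\pm$. As $N\to\infty$, the first $k-1$ of them become equidistributed in $\T^{k-1}$ when $(t_1,\dots,t_{k-1})$ ranges over any fixed polytope. Therefore, for every $k\ge2$,
\[
\int_{t_1+\dots+t_k=1}\prod_{i=1}^k\frac{1_T(t_i)}{t_i}\longrightarrow
\int_{\substack{t_1+\dots+t_k=1\\ t_1,\dots,t_k>\eps}}\frac{K^\pm(\delta'(t_1),\dots,\delta'(t_k))}{t_1\dotsm t_k}.
\]

Fix a large $N$ and apply the argument of Section~\ref{ss:bounds} to the family $\{p\colon t_p\in T\}$. Its profile is $1_T$, for which $F_\eps^+=F_\eps^-$, and only $a=1$ occurs. The family contains all but $O(1)$ of the primes near $x$ for the upper sign in the long case, and none of them otherwise. So the ratio in \eqref{eq:sandwich} converges, uniformly in $h$. Its limit is as close as we wish to $\Phi_\eps^-(1)$ for the lower sign, and to $\Phi_\eps^+(1)+\iota e^{\gamma-\lambda_\eps}$ for the upper sign.

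Now let $\eps$ tend to $0$ along a suitable sequence, with the accuracy of these approximations increasing, all sufficiently slowly as $x\to\infty$. We obtain two families with profile $\delta$, for which the ratio tends to
\[
\liminf_{\eps\to0}\Phi_\eps^-(1)\qquad\text{and}\qquad\limsup_{\eps\to0}\Phi_\eps^+(1)+\iota e^{\gamma-\lambda}
\]
respectively. Comparing with \eqref{eq:sandwich}, we conclude that the limits \eqref{eq:R} exist and that the bounds are attained. If $\int_0^1\delta(t)^3\,dt/t=\infty$, then $\lambda=\infty$, and $R^+(\delta)=R^-(\delta)$ by Lemma~\ref{le:equi}. This completes the deduction of Theorems~\ref{th:main} and \ref{th:short}.

\subsection{Deduction of Theorem~\ref{th:crit} and Corollary~\ref{cor:int}}

\begin{proof}[Proof of Theorem~\ref{th:crit}]
Statements (i) and (ii) are equivalent by Theorem~\ref{th:main}. By \eqref{eq:Kpos}, statement (iii) says that $F_r^-(1)>0$ for some $r>0$, so (ii) implies (iii).

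Conversely, suppose that $F_r^-(1)>0$. Choose $c>0$ and $0<s<r$ such that $F_r^-\ge c$ on $[1-s,1]$. For $\eps<s/2$, keep only the part of $F_\eps^-(1)$ in which at least two variables exceed $r$ and all the others are at most $s/2$. By \eqref{eq:Kmono}, this part is at least
\[
c\sum_{j\ge0}\frac1{j!}\int_{\substack{t_1,\dots,t_j\in(\eps,s/2]\\ t_1+\dots+t_j\le s}}\prod_{i=1}^j\delta(t_i)\frac{dt_i}{t_i}
=c\,e^{\lambda_\eps-\lambda_{s/2}}\,\mathbb P(\Sigma_{s/2}\le s).
\]
The probability is at least $1/2$ by \eqref{eq:moments}. Hence $R^-(\delta)\ge ce^{-\lambda_{s/2}}/2>0$.
\end{proof}

To relate (iii) to \eqref{eq:MS} we use, as \cite{GKM,MS} do, the following result (see \cite{LP} for a proof).

\begin{bbthm}
Let $0<\alpha\le1$. Every open set $T\subseteq(0,\alpha)$ with $\int_Tdt/t>\alpha$ contains elements, not necessarily distinct, with sum $1$.
\end{bbthm}

\begin{lemma}\label{le:bb}
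If $\int_0^\alpha\delta(t)\,dt/t>\alpha$ for some $\alpha\in(0,1]$, then \textup{(iii)} holds.
\end{lemma}

\begin{proof}
By Lusin's theorem there is a compact set $C\subseteq(0,\alpha)$ of Lebesgue points of $\delta$ such that $\delta|_C$ is positive and continuous, and $(1-\eta)\int_C\delta(t)\,dt/t>\alpha$ for some $\eta>0$. The set
\[
T=\bigl\{t\in C\colon\|(N+\tfrac12)t\|\le(1-\eta)\delta(t)/2\bigr\}
\]
is compact, and by equidistribution $\int_Tdt/t>\alpha$ for a large integer $N$. Apply Bleichenbacher's theorem to shrinking open neighborhoods of $T$. The number of summands is bounded, so by compactness there are $t_1,\dots,t_k\in T$ with sum $1$. Here $k\ge2$, and
\[
\frac12=\Bigl\|\sum_i(N+\tfrac12)t_i\Bigr\|\le\frac{1-\eta}2\sum_i\delta(t_i).
\]
Thus $\sum\delta(t_i)>1$. Since the $t_i$ are Lebesgue points, a positive measure of nearby partitions also satisfy the inequalities in (iii).
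\end{proof}

In particular, Theorem~\ref{th:crit} contains the theorem of \cite{MS} for fixed $u$ and $v$.

\begin{proof}[Proof of Corollary~\ref{cor:int}]
Suppose that the count is $o(xV)$ along some sequence of $x,\CP,T$. Put $X=T+x$. Passing to a subsequence, we may assume that $\log X/\log x\to A$ with $1\le A<2-2/u$. We may also assume that $\CP'=\CP\cap[2,x^{1/u}]$, viewed as a family indexed by $X$, has a profile $\delta$. By \eqref{eq:MS},
\[
\int_0^{1/(uA)}\delta(t)\frac{dt}t\ge\frac{1+\eps_0}u>\frac1{uA},
\]
so $R^-(\delta)>0$ by Lemma~\ref{le:bb} and Theorem~\ref{th:crit}. Since $1/A>1/2+1/(uA)$, Theorem~\ref{th:short} applies at $X$ with $h=x$. The product $V$ belonging to $\CP'$ and $X$ is $\gg_u$ the one belonging to $\CP$ and $x$. This is a contradiction.
\end{proof}

\section{Proving Proposition~\ref{prop:k}: an outline}

In case (A) the measures $\nu_i$ have to be understood at a scale far below that at which we can count primes. We therefore work with their Fourier transforms. The products over $S_1$ and over $S_2$ are bounded in $L^2$, and a remaining factor is large only near boundedly many frequencies. So the count hardly changes if we convolve every $\nu_i$ with a probability measure whose transform is close to $1$ at those frequencies.

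We do this twice. Averaging over a Bohr set turns $\nu_i$ into a function bounded by $1+o(1)$. Averaging along a short arithmetic progression then makes all these functions nearly periodic, with one common period. The period is small but bounded below, so the mean over a period is determined by the profile. We can then apply the rearrangement inequality one period at a time.

The tools are collected in Section~\ref{sec:aux}, and the argument is carried out in Section~\ref{sec:A}. Case (B) is simpler and is treated in Section~\ref{sec:B}.

\section{Auxiliary results}\label{sec:aux}

\begin{lemma}[Convolutions on the circle]\label{le:circle}
Let $k\ge2$, and let $f_1,\dots,f_k\colon\T\to[0,1]$ be measurable with integrals $d_1,\dots,d_k$. Then everywhere on $\T$,
\[
K^-(d_1,\dots,d_k)\le f_1*\dots*f_k\le K^+(d_1,\dots,d_k).
\]
\end{lemma}

\begin{proof}
Let $u_j=f_1*\dots*f_j$ and $v_j=1_{A(d_1)}*\dots*1_{A(d_j)}$. We show by induction that
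\begin{equation}\label{eq:major}
\int_Eu_j\le\int_{A(|E|)}v_j\qquad\text{for all measurable }E\subseteq\T.
\end{equation}
This is clear for $j=1$. For $j\ge2$, write $u_{j-1}=\int_0^1 1_{u_{j-1}>s}\,ds$ and apply the Riesz--Sobolev inequality to each level set. This gives
\[
\int_Eu_j\le\int_\T u_{j-1}^*\,\phi,\qquad\phi=1_{A(d_j)}*1_{A(|E|)},
\]
where $u_{j-1}^*$ is the symmetric decreasing rearrangement of $u_{j-1}$. The function $\phi$ is even and non-increasing on $[0,1/2]$, so it is a superposition of indicator functions of arcs $A(c)$. For each such arc the induction hypothesis gives
\[
\int_{A(c)}u_{j-1}^*=\sup_{|E'|=c}\int_{E'}u_{j-1}\le\int_{A(c)}v_{j-1}.
\]
Hence $\int_Eu_j\le\int_\T v_{j-1}\phi=\int_{A(|E|)}v_j$, which proves \eqref{eq:major}.

Both $u_k$ and $v_k$ are continuous, and they have the same integral. Letting $E$ be an arc shrinking to a point gives $u_k\le v_k(0)$. Letting $E$ be the complement of such an arc gives $u_k\ge v_k(1/2)$.
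\end{proof}

\begin{lemma}[Equidistribution of the primes]\label{le:VK}
Fix $c>0$. Uniformly for $c\le a<b\le2$ and $|\xi|\le x^2$,
\[
\sum_{a<t_p\le b}\frac{t_p}p\,e(-\xi t_p)=\int_a^be(-\xi t)\,dt+o(1),
\]
where the sum is over all primes in the range.
\end{lemma}

\begin{proof}
Perron's formula and the Vinogradov--Korobov zero-free region \cite[Theorem 8.29]{IK} give the standard estimate
\[
\sum_{p\le z}p^{-i\upsilon}\log p=\frac{z^{1-i\upsilon}}{1-i\upsilon}+O_A\bigl(z\exp(-(\log z)^{1/4})\bigr)\qquad(|\upsilon|\le z^A).
\]
Take $\upsilon=2\pi\xi/L$, insert the weight $1/p$ by partial summation, and divide by $L$.
\end{proof}

In the next two lemmas the $\nu_i$ are as in Proposition~\ref{prop:k}. Each has total mass at most $1+o(1)$.

\begin{lemma}[Mean values]\label{le:mean}
Let $\Xi=x^{\tau'}$ with $\tau'>0$ fixed. If $\sum_{i\in S}a_i>\tau'$, then
\[
\int_{|\xi|\le\Xi}\prod_{i\in S}|\widehat{\nu_i}(\xi)|^2\,d\xi\ll1.
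\]
\end{lemma}

\begin{proof}
Let $\nu_S$ be the convolution of the $\nu_i$ with $i\in S$. It is supported on points $\log n/L$, where $n>x^{\sum_Sa_i}$ and $n$ has no prime factor $\le x^{\min a_i}$. It gives such a point mass $O(1/n)$.

Put $\omega=1/(2\Xi)$. An interval of length $\omega$ meeting the support corresponds to a range $Y\le n\le Ye^{\omega L}$. This has length $\asymp Y\omega L$, which is at least a fixed power of $x$. By the upper bound sieve it contains $O(Y\omega)$ of the integers $n$ in question. So the interval has $\nu_S$-measure $O(\omega)$.

If $U$ is the uniform probability measure on $[0,\omega]$, it follows that $\nu_S*U$ is a bounded function with bounded integral. Since $|\widehat U(\xi)|\gg1$ for $|\xi|\le\Xi$, the claim follows from Plancherel's theorem.
\end{proof}

\begin{lemma}[Large values]\label{le:large}
Fix $\eta\in(0,1)$ and an index $l$. For large $x$ and $\Xi\le x$, there are at most $3\eta^{-2}$ points of $[-\Xi,\Xi]$ such that every $\xi\in[-\Xi,\Xi]$ with $|\widehat{\nu_l}(\xi)|\ge\eta$ is within $\eta^{-2}$ of one of them.
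\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_d$ be a maximal $\eta^{-2}$-separated set of such $\xi$. For suitable $c_j$ of modulus $1$ we have $\eta d\le\int|\sum_jc_je(-\xi_jt)|\,d\nu_l(t)$. Apply the Cauchy--Schwarz inequality, extend the resulting sum to all primes with $t_p\in I_l$, and expand the square. By Lemma~\ref{le:VK},
\[
\eta^2d^2\le(1+o(1))\Bigl(d+d^2\Bigl(\frac{\eta^2}\pi+o(1)\Bigr)\Bigr).
\]
Hence $d\le3\eta^{-2}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:k} in case (A)}\label{sec:A}

Fix a smooth, compactly supported function $w\ge0$. For measures $\mu_1,\dots,\mu_k$ put
\[
W(\mu_1,\dots,\mu_k)=\frac1\Delta\int w\Bigl(\frac{s-y}\Delta\Bigr)d(\mu_1*\dots*\mu_k)(s)
=\int_\R\widehat w(-\Delta\xi)e(\xi y)\prod_{i=1}^k\widehat{\mu_i}(\xi)\,d\xi.
\]
Approximating $1_{(-1,0]}$ from above and below by such $w$, we see that it suffices to prove
\begin{equation}\label{eq:goal}
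\CK^-(y_0)\int w-o(1)\le W(\nu_1,\dots,\nu_k)\le\CK^+(y_0)\int w+o(1).
\end{equation}

Choose $\tau'\in(\tau,1)$ smaller than both sums $\sum_{i\in S_j}a_i$, and put $\Xi=x^{\tau'}$. Choose also an index $l\notin S_1\cup S_2$. Let $\eta>0$ be small and fixed. Implied constants below do not depend on $\eta$ unless indicated, though the terms $o(1)$ may. Let
\[
\CS=\{|\xi|\le\Xi\colon|\widehat{\nu_l}(\xi)|\ge\eta\}.
\]
By Lemma~\ref{le:large}, every point of $\CS$ is within $\eta^{-2}$ of one of some points $\xi_1,\dots,\xi_d\in[-\Xi,\Xi]$. Adding points if necessary, we take $d=\lfloor3\eta^{-2}\rfloor$.

\subsection{Smoothing does not change the count}
Let $\sigma$ be a probability measure with $\widehat\sigma=1+O(\eta)$ on $\CS$. We claim that
\begin{equation}\label{eq:transfer}
W(\nu_1,\dots,\nu_k)=W(\nu_1*\sigma,\dots,\nu_k*\sigma)+O(\eta)+o(1).
\end{equation}
The range $|\xi|>\Xi$ contributes $o(1)$ to both Fourier integrals, because $\widehat w$ decays rapidly and $\Delta\Xi\ge x^{\tau'-\tau}$. For $|\xi|\le\Xi$ we have $|\widehat{\nu_l}(\xi)(1-\widehat\sigma(\xi)^k)|\ll\eta$, whether or not $\xi\in\CS$. Finally,
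\[
\int_{|\xi|\le\Xi}\prod_{i\ne l}|\widehat{\nu_i}(\xi)|\,d\xi\ll1
\]
by the Cauchy--Schwarz inequality and Lemma~\ref{le:mean}, applied to $S_1$ and $S_2$. This proves \eqref{eq:transfer}.

\subsection{Making the measures bounded}
Put $\kappa=\eta^3$ and $Q(s)=d^{-1}\sum_j\sin^2\pi\xi_js$. Divide $\T^d$ into $O_\eta(1)$ cubes of side at most $\kappa/(2\pi)$. For one of them, the set of $s\in[0,\kappa]$ with $(\xi_js)_j$ in that cube has measure $\gg_\eta1$. Taking differences, we see that
\[
\bigl|\{|s|\le\kappa\colon Q(s)\le\kappa^2/2\}\bigr|\gg_\eta1.
\]
For a positive integer $M$, define a probability density
\[
\beta(s)=Z_0^{-1}\,1_{|s|\le\kappa}\,(1-Q(s))^M.
\]
The normalizing constant satisfies $Z_0\gg_\eta(1-\kappa^2/2)^M$, whereas $(1-Q)^M\le(1-\kappa^2)^M$ wherever $Q\ge\kappa^2$. So we can fix $M$, depending only on $\eta$, such that $\int Q\beta\le2\kappa^2$. If $|\xi-\xi_j|\le\eta^{-2}$, then
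\[
|1-\widehat\beta(\xi)|\ll\int|\sin\pi\xi_js|\,\beta(s)\,ds+\eta^{-2}\kappa\ll(\sqrt d+\eta^{-2})\kappa\ll\eta.
\]
Thus $\widehat\beta=1+O(\eta)$ on $\CS$.

The function $Z_0^{-1}(1-Q)^M$ is a trigonometric polynomial with $O_\eta(1)$ terms. Its coefficients are $O_\eta(1)$ and its frequencies are at most $M\Xi$ in size. We apply Lemma~\ref{le:VK} to each term. This gives, uniformly for $s$ within $\kappa$ of $I_i$,
\[
\nu_i*\beta(s)\le\sum_p\frac{t_p}p\,\beta(s-t_p)=\int\beta+o(1)=1+o(1).
\]
For other $s$ the left side vanishes.

\subsection{Making them nearly periodic}
Put $q_0=\lceil\eta^{-2}\rceil^d$ and $\omega_0=\eta^4/q_0$. By Dirichlet's approximation theorem there is an integer $1\le q\le q_0$ such that $\omega=q\omega_0$ satisfies $\|\xi_j\omega\|\le\eta^2$ for every $j$. Then $\omega_0\le\omega\le\eta^4$, and $\|\xi\omega\|\le2\eta^2$ for all $\xi\in\CS$.

Let $\mu$ be the uniform probability measure on $\{j\omega\colon0\le j<\lceil1/\eta\rceil\}$. Then $\widehat\mu=1+O(\eta)$ on $\CS$. So \eqref{eq:transfer} holds for $\sigma=\beta*\mu$, which is supported in $[-\eta,\eta]$. The functions $G_i=\nu_i*\sigma$ satisfy
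\begin{equation}\label{eq:G}
0\le G_i\le1+o(1),\qquad G_i(s+\omega)=G_i(s)+O(\eta),
\end{equation}
the second estimate because the difference telescopes.

Let $U$ be the uniform probability measure on $[-\omega,0]$, and put
\[
m_i(t)=G_i*U(t)=\frac1\omega\int_0^\omega G_i(t+u)\,du.
\]
By the definition of the profile, the distribution function of $\nu_i$ converges uniformly to that of $\delta_i(t)\,dt$. Since $\omega\ge\omega_0$, and $\omega_0$ does not depend on $x$, we have $m_i=\delta_i*U*\sigma+o(1)$ uniformly. All these functions have bounded support, so
\begin{equation}\label{eq:m}
\|m_i-\delta_i\|_1\le\Omega(\eta)+o(1),\qquad\Omega(\eta):=\max_i\sup_{|s|\le2\eta}\|\delta_i(\cdot+s)-\delta_i\|_1.
\end{equation}
Note that $\Omega(\eta)\to0$ as $\eta\to0$.

\subsection{Applying the rearrangement inequality}
Shifting the variables and averaging over the shifts, we can write $G_1*\dots*G_k(s)$ as
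\[
\int_{t_1+\dots+t_k=s}\biggl(\frac1{\omega^{k-1}}\int_{[0,\omega)^{k-1}}G_k\Bigl(t_k-\sum_{i<k}u_i\Bigr)\prod_{i<k}G_i(t_i+u_i)\,du_i\biggr).
\]
The outer integral may be restricted to $|t_i|\le2$. By \eqref{eq:G}, replacing $-\sum u_i$ by its residue modulo $\omega$ in $[0,\omega)$ changes the inner expression by $O(\eta)$. After this replacement the inner expression is exactly $f_1*\dots*f_k(0)$, where $f_i$ is the function on $\T$ given by $f_i(v)=G_i(t_i+\omega v)$ for $0\le v<1$.

Each $f_i$ takes values in $[0,1+o(1)]$ and has integral $m_i(t_i)$. We divide by $1+o(1)$ and apply Lemma~\ref{le:circle}. Up to an error $O(\eta)+o(1)$, the inner expression therefore lies between $K^-(m_1(t_1),\dots,m_k(t_k))$ and $K^+(m_1(t_1),\dots,m_k(t_k))$. Integrating, and using \eqref{eq:Kbasic} and \eqref{eq:m}, we obtain uniformly in $s$
\[
\CK^-(s)-\mathcal E\le G_1*\dots*G_k(s)\le\CK^+(s)+\mathcal E,\qquad\mathcal E=O(\eta+\Omega(\eta))+o(1).
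\]
Now $W(G_1,\dots,G_k)=\int w(u)\,G_1*\dots*G_k(y+\Delta u)\,du$, and $\CK^\pm$ are continuous. Combining this with \eqref{eq:transfer} and letting $\eta\to0$ proves \eqref{eq:goal}. \qed

\section{The case of two primes}\label{sec:B}

It remains to prove case (B) of Proposition~\ref{prop:k}. Here
\[
K^-(d_1,d_2)=\max(0,d_1+d_2-1),\qquad K^+(d_1,d_2)=\min(d_1,d_2).
\]
Let $G_i$ be the convolution of $\nu_i$ with the uniform probability measure on $[0,L^{-3}]$. The prime number theorem with its classical error term gives $0\le G_i\le1+o(1)$. Also $G_i\to\delta_i$ weakly in $L^2(\R)$. Since $L^{-3}=o(\Delta)$ and $G_1*G_2$ is bounded,
\[
(\nu_1*\nu_2)\bigl((y-\Delta,y]\bigr)=\int_{y-\Delta}^yG_1*G_2(s)\,ds+o(\Delta).
\]
So it is enough to bound $G_1*G_2(s)$ whenever $s=s(x)\to y_0$. For such $s$, the functions $G_2(s-\cdot)$ converge weakly to $\delta_2(y_0-\cdot)$.

Let $E=\{t\colon\delta_1(t)+\delta_2(y_0-t)>1\}$. Since $ab\ge a+b-1$ for $a,b\in[0,1]$,
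\[
G_1*G_2(s)\ge\int_E\bigl(G_1(t)+G_2(s-t)-1\bigr)\,dt-o(1)=\CK^-(y_0)-o(1).
\]
Similarly, with $E'=\{t\colon\delta_1(t)\le\delta_2(y_0-t)\}$,
\[
G_1*G_2(s)\le\int_{E'}G_1(t)\,dt+\int_{\R\setminus E'}G_2(s-t)\,dt+o(1)=\CK^+(y_0)+o(1).
\]
This finishes the proof of Proposition~\ref{prop:k}, and so, by Section~\ref{sec:red}, of all the results in the introduction. \qed

\end{document}
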